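\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbS}{\mathbb S}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\capa}{cap}

\begin{document}
\title{The quasisymmetry classes of Mandelbrot percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
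We determine when two independent realisations of planar Mandelbrot percolation are
quasisymmetrically equivalent, answering a question of Athreya and Troscheit. The answer changes
exactly at the connectivity threshold. Below the threshold, two nonempty realisations are almost
surely equivalent, even when their subdivision numbers and retention probabilities differ. This
holds in every ambient dimension, and that dimension is the only invariant. At and above the
threshold, two planar realisations are almost surely inequivalent, and almost every realisation
has no quasisymmetric self-map other than the identity.
\end{abstract}
\maketitle

\part{Introduction and main results}

\section{Introduction}

\paragraph*{\bf Mandelbrot percolation}
Fix integers $d\geq1$ and $M\geq2$, and let $M^{-d}<p<1$. Cut $[0,1]^d$ into $M^d$ equal cubes,
keep each independently with probability $p$, and repeat inside the cubes that were kept. The limit
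set is nonempty with positive probability, and $E$ denotes this set \emph{conditioned to be
nonempty}. See \cite{KT} for a survey of the model. Let $p_c(d,M)$ be the supremum of those $p$ for
which the limit set is almost surely totally disconnected. Chayes--Chayes--Durrett \cite{CCD} showed
that $p_c(2,M)<1$, and that \emph{nontrivial} components, meaning those with more than one point,
are already present at $p=p_c(2,M)$. We call $p<p_c$ the \emph{dust regime} and $p\geq p_c$ the
\emph{connected regime}.

\paragraph*{\bf Flexibility and rigidity}
Two deterministic theorems mark the extremes of quasisymmetric geometry. By David--Semmes
\cite{DS}, every compact, doubling, uniformly perfect and uniformly disconnected space is
quasisymmetrically equivalent to the Cantor set. By Bonk--Merenkov \cite{BM}, every quasisymmetric
self-map of the standard Sierpi\'nski carpet is an isometry. Mandelbrot percolation lacks the
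uniformity behind both results, since every finite pattern occurs somewhere in it. Earlier work on
its quasisymmetric images concerns their dimensions, see Rossi--Suomala \cite{RS} and, for two
variants of the model, Anttila--Eriksson-Bique--Py\"or\"al\"a \cite{AEP}.

\paragraph*{\bf Independent realisations}
Miller--Tian \cite{MT} proved that the Brownian sphere is quasisymmetrically rigid and that
independent copies are inequivalent. In the opposite direction, Athreya--Troscheit \cite{AT}
deduced from their classification of Galton--Watson trees that independent \emph{strongly
separated} fractal percolation sets are equivalent. In Mandelbrot's model the cubes touch, and the
family tree no longer determines the metric. Among their further directions, they ask whether two
independent realisations of this model with the same parameters are equivalent.

\subsection{The classification}

In the plane we answer this question for every pair of parameters, the critical ones included.

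\begin{theorem}[Planar classification]\label{thm:main}
Let $E,E'$ be independent planar Mandelbrot percolation sets with parameters $(M,p)$ and $(M',p')$.
If $p<p_c(2,M)$ and $p'<p_c(2,M')$, then they are almost surely quasisymmetrically equivalent. In
every other case they are almost surely not quasisymmetrically equivalent.
\end{theorem}

Each half follows from a stronger statement.

\begin{theorem}[Universality in the dust regime]\label{thm:dust}
Let $E,E'$ be independent Mandelbrot percolation sets with parameters $(d,M,p)$ and $(d',M',p')$,
both in the dust regime. Almost surely, they are quasisymmetrically equivalent if and only if
$d=d'$.
\end{theorem}

\begin{theorem}[Rigidity in the connected regime]\label{thm:rigid}
Let $d=2$ and $p_c(2,M)\leq p<1$.
\begin{enumerate}[(i)]
\item For each fixed compact metric space $S$, almost surely no nontrivial component of $E$ is
quasisymmetrically equivalent to $S$.
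\item Almost surely, no two distinct nontrivial components of $E$ are quasisymmetrically
equivalent.
\item Almost surely, every quasisymmetric homeomorphism between relatively open subsets of $E$ is
the identity.
\end{enumerate}
\end{theorem}

\subsection{Ideas of the proof}

\paragraph*{\bf Matching}
In the dust regime we repeatedly split both sets into separated, conditionally independent parts
and match the parts. As in \cite{AT}, we control a negative moment of the probability that a given
part matches an independent one. A related recursion appears in Basu--Sly \cite{BS}, and clusters
of touching cells were used to classify deterministic dusts by Luo--Lau \cite{LL}. The difficulty
here comes from arbitrarily large clusters, whose Euclidean shape has to be reproduced. We show that
such a cluster is far less likely than a separated configuration which imitates it with bounded
distortion.

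\paragraph*{\bf Capacities}
In the connected regime we first show that the nontrivial components are Sierpi\'nski carpets. For
$p$ near one, Liu--Zhuang \cite{LZ} showed that the limit set contains a carpet with positive
probability. Our argument uses local modifications in the spirit of Aizenman--Grimmett \cite{AG}.
We then attach a capacity to each pair of peripheral circles. It is modelled on Schramm's
transboundary extremal length \cite{Sch}, the carpet modulus of \cite{BM} and the carpet energy of
Ntalampekos \cite{Nt}. We cannot assume that a map between our carpets extends quasiconformally to
the plane. We therefore use an intrinsic class of test functions, resembling the absolutely
continuous functions of Mal\'y \cite{Ma}. Finally, we prove that the capacities have no atoms by a
perturbation that is small in total variation, as in Chatterjee's method \cite{Ch}.

\subsection{Organisation}
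Part~\ref{part:dust} proves Theorem~\ref{thm:dust}. Part~\ref{part:conn} proves
Theorem~\ref{thm:rigid}, independently of Part~\ref{part:dust}, and then deduces
Theorem~\ref{thm:main}.

\section{Notation and preliminaries}

\subsection{Cubes and chains}
We use the maximum norm. A \emph{cube} of level $n\geq0$ is a closed cube of the grid
$M^{-n}\mathbb Z^d$, and $jQ$ is the concentric $j$-fold enlargement of $Q$. Each cube is
\emph{removed} independently with probability $1-p$. A cube in $[0,1]^d$ is \emph{retained} if it
lies in no removed cube of positive level. The limit set consists of the points that lie in a
retained cube of every level.

A \emph{chain} in a family of cubes is a finite sequence of its members in which consecutive ones
meet. It \emph{joins} $X$ to $Y$ if its first cube meets $X$ and its last meets $Y$. The
\emph{clusters} of the family are its classes under connection by chains. In geometric statements
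we identify chains and clusters with their unions.

We often use \emph{finite modification}: if each configuration in an event of positive probability
can be moved into a second event by changing finitely many states, then the second event has
positive probability. All measures are completed, so that analytic sets are measurable.

\begin{lemma}[Peierls estimate]\label{lem:peierls}
There is $a_*=a_*(d)>0$ with the following property. Let the unit cubes carry independent random
families of subcubes, identically distributed up to translation. Suppose that the members inside
$[-1,2]^d$ contain a chain of diameter at least $1$ with probability at most $a_*$. Then, for
$t\geq1$, the probability that some chain meeting $[0,1]^d$ has diameter at least $t$ is at most
$e^{-t}$.
\end{lemma}

\begin{proof}
The unit cubes carrying such a chain contain a path of $m=\lceil t/2\rceil$ distinct touching cubes,
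the first of which meets $[0,1]^d$. For every $Q$ on this path, $3Q$ contains a chain of diameter at
least $1$. At least $m/3^d$ of the blocks $3Q$ have disjoint interiors, and there are at most
$3^{dm}$ paths. Choose $a_*$ with $3^da_*^{3^{-d}}\leq e^{-2}$.
\end{proof}

\subsection{Quasisymmetries}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f$ between metric spaces is
\emph{$\eta$-quasisymmetric} if $|x-y|\leq t|x-z|$ implies $|f(x)-f(y)|\leq\eta(t)|f(x)-f(z)|$.
Inverses and compositions of quasisymmetric maps are quasisymmetric \cite[Chapter~10]{He}.

\begin{lemma}\label{lem:limit}
Let compact Euclidean sets $X_n,Y_n$ converge in the Hausdorff metric to sets $X,Y$ with more than
one point. If there are $\eta$-quasisymmetric homeomorphisms $f_n\colon X_n\to Y_n$, then there is
one from $X$ onto $Y$.
\end{lemma}

\begin{proof}
We have $|f_n(x)-f_n(y)|\leq\eta(2|x-y|/\diam X_n)\diam Y_n$, and a similar bound for the inverses.
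A subsequential limit of the graphs is thus the graph of a homeomorphism $X\to Y$, and it inherits
the defining inequality.
\end{proof}

\section{Further directions}

We do not decide the connected regime for $d\geq3$, because our invariant relies on planar
topology. In the dust regime, we do not know whether the equivalence can be realised by a
quasiconformal homeomorphism of $\bbR^d$.

\part{Universality in the dust regime}\label{part:dust}

Until the end of Section~\ref{sec:matching} we fix two models in the dust regime with the same $d$.
Every construction is made for both, and $M'$ refers to the model other than the one under
discussion.

\section{From splittings to quasisymmetries}

A \emph{scaled set} $(X,r)$ is a nonempty compact set $X\subseteq\bbR^d$ with a rational
\emph{scale} $r>0$. Let $D\geq2$. A \emph{$D$-splitting} of $(X,r)$ is a partition of $X$ into
finitely many scaled sets $(X_i,r_i)$, possibly just one, such that
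\[
r_i\leq(1-1/D)r,\qquad \diam X_i\leq Dr_i,\qquad \dist(X_i,X_j)\geq r_i/D\quad(j\neq i).
\]
It is \emph{compatible} with a $D$-splitting $(Y_i,s_i)$ of $(Y,s)$ with the same index set if
\[
\frac{s_i/s}{r_i/r}\in[D^{-1},D]\qquad\text{and}\qquad
\frac{\dist(Y_i,Y_j)/s}{\dist(X_i,X_j)/r}\in[D^{-1},D]\quad(j\neq i).
\]
Let $X\sim_0Y$ hold for all scaled sets. Write $X\sim_{h+1}Y$ if there are compatible $D$-splittings
with $X_i\sim_hY_i$ for all $i$. These relations are symmetric, decrease with $h$, and are unchanged
when either set is translated or dilated together with its scale. They are Borel, since a compact
set has only countably many splittings.

\begin{lemma}[Transfer]\label{lem:transfer}
If $X$ and $Y$ have more than one point and $X\sim_hY$ for all $h$, then they are
quasisymmetrically equivalent.
\end{lemma}

\begin{proof}
Put $\gamma=1-1/D$ and define $A$ by $D=\gamma^{-A}$. Constants $C$ depend only on $D$. The relation
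$X\sim_hY$ gives $h$ generations of nested partitions of both sets. Choosing one point in each part
of the last generation gives a bijection $f$ between finite subsets, which become dense as
$h\to\infty$.

For a chosen point $x$, let $r_n,s_n$ be the scales of the parts of generation $n$ containing $x$
and $f(x)$. Let $y,z\neq x$ be chosen points, and let $n,m$ be the last generations in which they,
respectively, share a part with $x$. The distance between points of two parts of a splitting is
comparable to the distance between those parts. Hence $|f(x)-f(y)|/|x-y|$ is comparable to
$s_n/r_n$, a ratio which changes by a factor of at most $D$ per generation. With $k=|n-m|$,
\[
t=\frac{|x-y|}{|x-z|}\quad\text{and}\quad t'=\frac{|f(x)-f(y)|}{|f(x)-f(z)|}
\qquad\text{satisfy}\qquad t'\leq C\gamma^{-Ak}t.
\]
If $n<m$, then $t\geq C^{-1}\gamma^{-k}$, so $t'\leq Ct^{1+A}$. If $n>m$, then $t'\leq C\gamma^k$,
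so $(t')^{1+A}\leq Ct$. Thus $f$ is quasisymmetric with
$\eta(t)=C\max\{t^{1+A},t^{1/(1+A)}\}$, and Lemma~\ref{lem:limit} applies.
\end{proof}

\section{Decomposing the dust}

\subsection{Surviving cubes}
A cube is \emph{alive} if it contains retained cubes of all later levels. Conditioned on survival,
the alive cubes form a Galton--Watson tree. Each chooses its set of alive children independently,
and every nonempty set has positive probability.

For $B=M^\ell$, a \emph{generation} now means $\ell$ levels, and \emph{offspring} are the alive
descendants one generation later. Declare some of the unit cubes in $[-1,2]^d$ alive and let them
reproduce independently. Let $\beta(B)$ be the largest probability, over these initial choices, that
their offspring contain a chain of diameter at least $1$.

\begin{lemma}\label{lem:beta}
There are $c,C>0$ such that $\beta(B)\leq CB^de^{-cB}$ for all $B=M^\ell$.
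\end{lemma}

\begin{proof}
Fill $[-1,2]^d$ with independent unconditioned copies of the construction. Let $b_\ell$ be the
probability that their retained cubes of level $\ell$ contain a chain of diameter at least $1$. These
events decrease. On their intersection, the union of the limit sets contains a nontrivial continuum.
A finite union of totally disconnected compact sets is totally disconnected, so $b_\ell\to0$.

Fix $\ell_0$ with $b_{\ell_0}\leq a_*$. For $\ell\geq\ell_0$, ignore all removals up to level
$\ell-\ell_0$ and apply Lemma~\ref{lem:peierls} to the cubes of that level. This gives
$b_\ell\leq(3B)^d\exp(-BM^{-\ell_0})$. Conditioning at most $3^d$ copies to survive costs a
constant factor.
\end{proof}

\subsection{Basic pieces}
Take a nonempty family of cubes of common side $r$ whose union has diameter at most $3B^2r$, and
place an independent scaled copy of $E$ in each. We call the union, with scale $r$, a \emph{basic
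piece}. It is \emph{standard} if there is only one cube.

\paragraph*{\bf The decomposition}
Fix $B\geq3$ and an integer $T\geq1$, and consider a basic piece of scale $r$. Let $\cA_T$ consist of
all its alive cubes of generation $T$. Given $\cA_k$, form the clusters of all offspring of its
members. \emph{Release} the clusters of diameter less than $rB^{-k}$, and let the other clusters
make up $\cA_{k+1}$. A cube of $\cA_k$ is \emph{bad} if it has offspring in $\cA_{k+1}$. Let $n$ be
the total number of bad cubes.

If $n<\infty$, the procedure stops and divides the piece into \emph{parts} as follows. Each cluster
released in generation $T+1$ is a part. A cluster released in generation $k+2$, with $k\geq T$,
contains a descendant of a bad cube of generation $k$. Assign the cluster to one such bad cube. The
clusters assigned to a bad cube $Q$ lie in $3Q$, and together they form one part. The scale of a part
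is the side of its cubes.

Below, $C_T$ denotes constants that depend on $T$, $B$ and the two models, but not on the piece.

\begin{lemma}[Decomposition and imitation]\label{lem:decomp}
Write $(X_i,r_i)$, $1\leq i\leq m$, for the parts.
\begin{enumerate}[(i)]
\item For all $j\geq0$, $\bbP(n\geq j)\leq C_T\bigl(eB^d\beta(B)^{3^{-d}}\bigr)^j$.
\item Given an outcome with $n<\infty$, the parts are independent basic pieces. Moreover,
$m\leq C_T+n$, $B^{-T-n-1}\leq r_i/r\leq B^{-T-1}$, and $\dist(X_i,X_j)\geq r_i$ for $j\neq i$.
\item The number of standard parts released in generation $T+1$ tends to infinity in probability as
$T\to\infty$, uniformly over basic pieces.
\item Fix an outcome with $n<\infty$. On an event of probability at least $C_T^{-1}B^{-C_1n}$, a
standard piece of scale $r$ from the other model is a union of conditionally independent standard
pieces $(Y_i,s_i)$, $1\leq i\leq m$, with
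\[
s_i\asymp r_i,\qquad s_i\leq\dist(Y_i,Y_j)\asymp\dist(X_i,X_j)\quad(j\neq i).
\]
The implied constants depend only on $B$ and $M'$. The constant $C_1$ depends on neither $B$ nor $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bad cubes form a forest rooted in $\cA_T$. Breadth-first exploration shows that the number
of possible rooted forests with $j$ vertices is at most
\[
\binom{\#\cA_T+jB^d}{j}\leq e^{\#\cA_T}(eB^d)^j.
\]
If $Q$ is bad, the offspring of the alive cubes of its generation in $3Q$ contain a chain whose
diameter is at least the side of $Q$. Given that generation, this has probability at most $\beta(B)$,
independently for blocks $3Q$ with disjoint interiors. By successive conditioning, a given forest is
entirely bad with probability at most $\beta(B)^{j/3^d}$.

(ii) We never inspect descendants of released cubes, which gives the independence. Distinct clusters
of cubes of one size are at least one side length apart, which gives the separation. The remaining
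bounds are immediate from the construction.

(iii) The number of alive cubes descending from a single cube tends to infinity. Each cube of
$\cA_T$ has a fixed positive probability of having just one offspring, lying in its interior. This
offspring is a standard part.

(iv) Rescale the given piece to have scale $1/(3B^2)$, and translate it into $[0,1]^d$. Choose
$x_i\in X_i$ and an $M'$-adic cube $R_i\subseteq[0,1]^d$ containing $x_i$, with side in
$(r_i/(4M'),r_i/4]$. For $j\neq i$, all distances between points of $R_i$ and $R_j$ lie between
$\frac12|x_i-x_j|$ and $\frac32|x_i-x_j|$. It therefore suffices that the alive tree of the other
model, stopped at the $R_i$, is exactly the tree spanned by the $R_i$. This has probability at least
$\varpi^V$, where $\varpi>0$ is the least probability of a set of alive children in that model and
$V$ counts the strict ancestors of the $R_i$.

Let $u$ be the side of the cubes of $\cA_T$. At most $C_T$ ancestors have side at least $u/(4B)$.
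Any other ancestor $R\supset R_i$ comes from a part assigned to a bad cube $Q$, and $x_i\in3Q$. For
each $Q$, at most $1+\log_2(4B^2)$ such ancestors are no larger than $Q$. If $R$ is larger than $Q$,
there is a bad cube $P\supseteq Q$ such that the ratio of the sides of $R$ and $P$ lies in $(1,B]$.
Then $R$ meets $3P$, which leaves at most $4^d(1+\log_2B)$ choices of $R$ for each $P$. Hence
$V\leq C_T+C(d)\,n\log B$.
\end{proof}

Put $\Lambda=257$. By Lemma~\ref{lem:beta}, we can now fix $B\geq3$, separately for each model, so
that
\begin{equation}\label{eq:B}
\Lambda B^{2C_1}\cdot eB^d\beta(B)^{3^{-d}}<1.
\end{equation}
In particular, $n$ is almost surely finite.

\subsection{Bundles}
To match two sets we need equal numbers of parts, so we allow parts to be grouped. A
\emph{$K$-bundle} is a union of $j\leq K$ independent basic pieces $(X_i,r_i)$ from one model, such
that the cubes of $X_i$ are at distance at least $r_i$ from those of the other pieces and the union of
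all the cubes has diameter at most $K\min_ir_i$. Its scale is $(2-1/j)\max_ir_i$. Every nonempty
subfamily of these pieces is again a $K$-bundle.

\begin{proposition}[Splitting a bundle]\label{prop:split}
For every $N\geq1$ there is $w_N\in(0,1]$ such that, for every $\delta>0$, there are $K$ and $D$
with the following property. Each $K$-bundle has a random $D$-splitting into $m$ conditionally
independent $K$-bundles. Each outcome is either \emph{regular} or \emph{exceptional} and has a
weight $w\in(0,1]$, and:
\begin{enumerate}[(a)]
\item A regular splitting has $w=w_N$ and $N+2$ parts, the first $N$ of which are standard. Any two
regular splittings are compatible under every bijection of their parts.
\item For every outcome, on an event of probability at least $w$, a standard piece of the other
model has a compatible $D$-splitting into conditionally independent standard pieces.
\item $\bbE[w^{-2}\Lambda^m;\text{ exceptional}]\leq\delta$.
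\end{enumerate}
\end{proposition}

\begin{proof}
In each model fix $N+2$ disjoint cubes of a common level in $[0,1]^d$. Let $w_N$ be the least
probability, over both models and $1\leq j\leq N+2$, that the alive cubes of that level are exactly
the first $j$ of them.

We shall choose $T$ and then $n_0$. Given these, Lemma~\ref{lem:decomp}(ii) lets us take
$K\geq3B^2$ so large that the parts of any decomposition with $n\leq n_0$ form a $K$-bundle.

Let $X$ be a $K$-bundle. Let $X^0$ be one of its basic pieces and $X^1$ the union of the others,
which we omit if it is empty. Decompose $X^0$.
\begin{enumerate}[(1)]
\item If $n\leq n_0$ and there are at least $N+2$ standard parts, split $X$ into $N$ standard parts,
the union of the other parts, and $X^1$. If $X^1$ is empty, use one more standard part in its place.
These outcomes are regular.
\item If $n\leq n_0$ and there are fewer standard parts, split $X$ into $X^1$ and the bundle formed
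by all parts of $X^0$. Put $w=w_N$.
\item If $n>n_0$, split $X$ into $X^1$ and the individual parts of $X^0$. Put
$w=w_NC_T^{-1}B^{-C_1n}$.
\end{enumerate}
Deleting one piece from a bundle multiplies its scale by at most $1-1/(2K^2)$. A bundle of parts of
$X^0$ has at most half the scale of $X$. It follows that all three are $D$-splittings for
$D\geq2K^2$.

In cases (1) and (2), all scales and mutual distances of the parts are comparable to the scale of
$X$, with constants depending only on $B,T,n_0,K$. For large $D$ this gives (a), and gives (b) by the
definition of $w_N$. In case (3), we first split the standard piece into two standard pieces, or one
if $X^1$ is empty. We then apply Lemma~\ref{lem:decomp}(iv) to one of them. This gives (b) for large
$D$.

By Lemma~\ref{lem:decomp}(iii), choose $T$ so that case (2) contributes at most $\delta/2$ to (c). By
Lemma~\ref{lem:decomp}(i),(ii) and \eqref{eq:B}, the contribution of case (3) is bounded by the tail
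of a convergent geometric series. Choose $n_0$ to make it at most $\delta/2$.
\end{proof}

\section{Matching the pieces}\label{sec:matching}

For a realisation $X$ of a bundle, put $\rho_h(X)=\bbP(X\sim_hY\mid X)$, where $Y$ is an independent
standard piece of the other model. Define
\[
a_h=\sup\bbP(X\not\sim_hY),\qquad
b_h=\sup\bbE\bigl[\rho_h(X)^{-2};\ \rho_h(X)<\tfrac1{16}\bigr].
\]
The first supremum is over pairs of independent $K$-bundles, one from each model. The second is over
$K$-bundles from either model.

\begin{proposition}[Uniform matching]\label{prop:match}
For every sufficiently small $\eps>0$ there are $K$ and $D$ such that $a_h,b_h\leq\eps$ for all $h$.
\end{proposition}

\begin{proof}
Fix $N$ with
\begin{equation}\label{eq:N}
2(N+2)\bigl((15/16)^{N-1}+N^{-2}\bigr)\leq\tfrac13,\qquad 16(N+2)N^{-2}\leq\tfrac13.
\end{equation}
Apply Proposition~\ref{prop:split} with $\delta=\eps/6$. By (c), a splitting is exceptional with
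probability at most $\delta$. Constants $C_N$ below do not depend on $\eps$. We have $a_0=b_0=0$.
Assume that $a_h,b_h\leq\eps\leq1$, and write $\rho=\rho_h$. Then $\bbE\rho(X)^{-2}\leq\Lambda$ for
every bundle.

\emph{The bound on $a_{h+1}$.} Condition on regular splittings of $X$ and $Y$. Call $(i,j)$ a failure
if $X_i\not\sim_hY_j$. Two failures with different first indices and different second indices occur
with probability at most $(N+2)^4\eps^2$. Otherwise all failures involve one common part. In that
case there is a bijection without failures, unless this part fails against every part on the other
side, including the $N$ standard ones. Since $\rho^2(1-\rho)^N\leq N^{-2}$,
\[
\bbE(1-\rho)^N\leq(15/16)^{N-1}a_h+N^{-2}b_h.
\]
By \eqref{eq:N}, we obtain $a_{h+1}\leq2\delta+(N+2)^4\eps^2+\eps/3\leq\eps$ for small $\eps$.

\emph{The bound on $b_{h+1}$.} Property (b) gives, for every outcome,
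\begin{equation}\label{eq:crude}
\rho_{h+1}(X)\geq w\prod_i\rho(X_i).
\end{equation}
By (c), exceptional outcomes therefore contribute at most $\delta$ to $b_{h+1}$.

Let $Y$ be a standard piece of the other model, with its random splitting $(Y_j)$. For a fixed
realisation $Z$ of a bundle, put
\[
q(Z)=\bbE\bigl[\#\{j\colon Z\not\sim_hY_j\};\text{ the splitting of $Y$ is regular}\bigr].
\]
Call $Z$ \emph{poor} if $\rho(Z)<1/16$ or $q(Z)>1/(16(N+2))$. Since $\bbE q(Z)\leq(N+2)\eps$,
Markov's inequality gives $\bbE[\rho(Z)^{-2};Z\text{ poor}]\leq C_N\eps$. By \eqref{eq:crude} and
independence, regular outcomes with two or more poor parts contribute at most $C_N\eps^2$.

Now fix a regular realisation of $X$ in which no part other than $X_i$ is poor. Then
$\sum_{k\neq i}q(X_k)\leq1/16$. With probability at least $1-\delta-1/4\geq1/2$, the splitting of $Y$
is regular and the conditional expected number of failures $(k,j)$ with $k\neq i$ is at most $1/4$.
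Condition on such a splitting, and put $s=\min\{\rho(X_i),1/(4N)\}$. Using independent coins, choose
independent events $A_j\subseteq\{X_i\sim_hY_j\}$, $j\leq N$, of probability exactly $s$.

For each $j\leq N$, consider the event that $A_j$ occurs, no other $A_{j'}$ occurs, and there is no
failure $(k,j')$ with $k\neq i$ and $j'\neq j$. The last two conditions do not involve $Y_j$, so this
event has probability at least $s(1-Ns-1/4)\geq s/2$. These $N$ events are disjoint, and each implies
$X\sim_{h+1}Y$. Hence
\[
\rho_{h+1}(X)\geq Ns/4=\min\{N\rho(X_i)/4,\ 1/16\}.
\]
If $\rho_{h+1}(X)<1/16$, then $\rho(X_i)<1/16$ and $\rho_{h+1}(X)^{-2}\leq16N^{-2}\rho(X_i)^{-2}$.
Summing over $i$ and using \eqref{eq:N}, we get $b_{h+1}\leq\delta+C_N\eps^2+\eps/3\leq\eps$ for small
$\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dust}]
Let $d=d'$. The sets $E,E'$ are standard pieces and almost surely have more than one point. By
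Proposition~\ref{prop:match}, with probability at least $1-\eps$ we have $E\sim_hE'$ for all $h$. They
are then quasisymmetrically equivalent by Lemma~\ref{lem:transfer}. Let $\eps\to0$.

Let $d>d'$. Almost surely, for every $n$ there is an alive cube $Q_n$ of $E$ all of whose subcubes $n$
levels down are alive. The rescaled sets $E\cap Q_n$ converge to $[0,1]^d$. If $f\colon E\to E'$ were
quasisymmetric, we could translate and rescale $f(E\cap Q_n)$ to have diameter one and pass to a
convergent subsequence. Lemma~\ref{lem:limit} would embed $[0,1]^d$ in $\bbR^{d'}$, which is
impossible.
\end{proof}

\part{Rigidity in the connected regime}\label{part:conn}

Throughout this part $d=2$ and $p_c\leq p<1$. We put $Q_0=[0,1]^2$.

\section{Separation of the clusters}

In this section all squares in the plane of level at least $0$ have random states, and chains and
clusters consist of \emph{removed} squares. To \emph{restore} a square is to declare it not removed. A
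\emph{vertex} is a corner of some square. A nonempty intersection of squares contains a vertex, and
almost surely
\begin{equation}\label{eq:V}
\text{each vertex is a corner of arbitrarily small removed squares in all four quadrants.}
\end{equation}

We use one known fact about the connected regime. For every $k$, with positive probability, the union
of independent unconditioned limit sets in the unit squares of $[0,k]\times[0,2]$ contains a
continuum joining the left and right sides. See \cite{CCD} and \cite[\S5]{DM}, and also
\cite[\S3]{FF}.

\begin{lemma}[Deep chains are small]\label{lem:deep}
Almost surely, for every bounded set $X$ and every $\delta>0$, there is $\ell$ such that all chains of
squares of level greater than $\ell$ that meet $X$ have diameter less than $\delta$.
\end{lemma}

\begin{proof}
Let $F_\ell$ be the limit set in the whole plane when removals up to level $\ell$ are ignored. These
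sets increase with $\ell$. For a square $Q$ of level $j$, the ring between $Q$ and $5Q$ is covered by
four rectangles of proportions $5\times2$. Each is crossed lengthwise by $F_j$ with positive
probability. Being crossed by some $F_\ell$ is a tail event, so it has probability one. Thus, for
large $\ell$, no path avoiding $F_\ell$ leads from $Q$ out of $5Q$. By \eqref{eq:V}, a chain of
squares of level greater than $\ell$ can be followed by a path avoiding $F_\ell$. So such a chain
stays in $5Q$ if it meets $Q$. Cover $X$ by finitely many small squares $Q$.
\end{proof}

In particular, a bounded family of squares has only finitely many clusters of diameter greater than
$\delta$. A \emph{window} is an axis-parallel rectangle $R$ whose corners are vertices. Its
\emph{$R$-clusters} are the clusters of the family of squares whose interiors meet $R$.

\begin{proposition}\label{prop:sep}
Almost surely, for every window $R$, no interior point of $R$ lies in the closures of two different
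$R$-clusters.
\end{proposition}

The proof counts certain pivotal configurations, called gates. Their expected number at each level
is at most one, and we show that touching clusters would produce too many.

\subsection{Gates}
Let $Q^-$ and $Q^+$ be the left and right neighbours of a square $Q$. Let $\cK(Q)$ be the family of
squares contained in $Q$. Let $\cW(Q)$ be the family of squares contained in one of the seven squares
of $3Q$, other than $Q^\pm$, that have the size of $Q$. Define the event
\[
I(Q)=\{\text{no chain in $\cW(Q)$ joins $Q^-$ to $Q^+$, or $Q$ to $\partial(3Q)$}\}.
\]
It has positive probability, by Lemma~\ref{lem:deep} and finite modification. Let $X^\pm(Q)$ be the
union of $Q^\pm$ and all chains in $\cK(Q)$ that meet it. On $I(Q)$, a \emph{contact} of $Q$ is an
interior point of $Q$ in the closures of both $X^-(Q)$ and $X^+(Q)$. Off $I(Q)$ there are no contacts.
Let $\tau$ be the number of contacts of $Q_0$.

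For $3Q\subseteq Q_0$, the \emph{gate} event $G(Q)$ consists of three conditions.
\begin{enumerate}[(G1)]
\item The squares $Q^\pm$ are removed, and chains in $\cK(Q_0)\setminus\cW(Q)$ join one of them to
$Q_0^-$ and the other to $Q_0^+$.
\item The event $I(Q_0)$ holds once all squares in $\cK(Q)$ are restored.
\item No removed square larger than $Q$ meets the interior of $3Q$.
\end{enumerate}
Let $\varphi_k$ be the sum of $\bbP(G(Q))$ over the squares $Q$ of level $k$ with $3Q\subseteq Q_0$.

\begin{lemma}[Concatenation]\label{lem:concat}
On $G(Q)\cap I(Q)$, the event $I(Q_0)$ holds and the two sets $X^\pm(Q)$ lie in the two sets
$X^\pm(Q_0)$, in some order. If $A$ depends only on $\cK(Q)$, then
\[
\bbP\bigl(G(Q)\cap I(Q)\cap A\bigr)\geq\bbP\bigl(G(Q)\bigr)\,\bbP\bigl(I(Q)\cap A\bigr).
\]
\end{lemma}

\begin{proof}
The inclusions follow from (G1). A chain in $\cW(Q_0)$ joining $Q_0$ to $\partial(3Q_0)$ has a
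subchain doing so outside $\cK(Q_0)$, which (G2) excludes. Suppose that a chain in $\cW(Q_0)$ joins
$Q_0^-$ to $Q_0^+$. Consider a maximal run of consecutive squares from $\cW(Q)$ that includes one from
$\cK(Q)$. By $I(Q)$, the run lies in the interior of $3Q$. By (G3), the squares just before and after
it lie in $Q^-$ or $Q^+$, and by $I(Q)$ they lie in the same one. Replace the run by that square. Doing
this for every such run contradicts (G2).

The events $G(Q)$ and $I(Q)\cap A$ share only the variables in $\cW(Q)\setminus\cK(Q)$, and both are
preserved by restoring those squares. Apply the Harris inequality to their conditional probabilities
given these variables.
\end{proof}

\begin{lemma}\label{lem:phi}
For every $p\in[p_c,1)$ and $k\geq1$, we have $\varphi_k\leq1$.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the expected number, on $I(Q_0)$, of level-$j$ squares in $Q_0$ that meet both
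$X^\pm(Q_0)$. Then $\pi_0=\bbP(I(Q_0))>0$, and Lemma~\ref{lem:concat} gives
$\pi_{k+j}\geq\varphi_k\pi_j$. Every square counted is pivotal for $I(Q_0)$.

The function $p\mapsto\bbP(I(Q_0))$ is increasing, hence differentiable almost everywhere. Apply
Russo's formula to finitely many squares at a time, and use monotonicity in the others. This shows
that the derivative, where it exists, is at least $\sum_j\pi_j$. Hence $\varphi_k<1$ for almost every
$p\in(p_c,1)$.

In the standard monotone coupling, a finite chain present at $p$ is present at all slightly larger
parameters. So $\varphi_k$ is right-continuous in $p$, and the lemma follows.
\end{proof}

\subsection{From contacts to gates}

\begin{lemma}\label{lem:surgery}
There is $C<\infty$ such that $\bbE\tau\leq C\liminf_{n\to\infty}n^{-1}\sum_{k\leq n}\varphi_k$.
\end{lemma}

\begin{proof}
Let $P$ be a square of level $k$ with $5P\subseteq Q_0$, and call the squares of level $k$
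\emph{cells}. A square is \emph{inner} if it lies in a cell of $3P$, and is a \emph{ring} square if it
lies in another cell of $5P$. Let $\cF_P$ be generated by the states of the non-inner squares. Let
$J(P)$ be the event that $P$ contains a contact of $Q_0$ and lies in no removed square. For
$L\leq\infty$, let $G_L(P)$ be the union of the events $G(Q)$ with $3Q\subseteq3P$ and $Q$ of level at
most $k+L$.

\emph{Step 1: inserting a gate.} We show that almost every configuration in $J(P)$ can be moved into
$G_\infty(P)$ by changing finitely many inner states. Call a cell \emph{covered} if it lies in a larger
removed square. Let $\Omega$ be the union of the cells that can be reached from $P$ through
side-adjacent uncovered cells of $3P$. Call a square \emph{outer} if it lies in no cell of $\Omega$.
Removed outer squares do not meet the interior of $\Omega$.

Let $x\in P$ be a contact. No neighbourhood of $x$ is covered by finitely many removed squares, since
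those containing $x$ would join $X^-(Q_0)$ to $X^+(Q_0)$. By \eqref{eq:V}, $x$ is not a vertex. So
either $x$ is interior to $\Omega$, or it lies on the common side of $P$ and a covered cell. In the
second case, a chain entering that cell can be extended by the removed square covering it, which
meets $P$. In both cases, each of $X^\pm(Q_0)$ meets $\Omega$.

Follow chains from $Q_0^\pm$ until they first meet $\Omega$. This gives removed outer squares $S^\pm$
that meet $\Omega$ and are joined to $Q_0^\pm$ by chains of outer squares in $\cK(Q_0)$. By
\eqref{eq:V}, after adding one square to each chain, we may assume that each $S^\pm$ has a side on
$\partial\Omega$.

Draw a thin simple corridor of equal small squares through the interior of $\Omega$, from the middle
of one of these sides to the middle of the other. Include a long horizontal stretch, and omit a square
$Q$ in the middle of it. We arrange that $3Q\subseteq\Omega$ and that the corridor meets the interior
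of $3Q$ only in the middle row. The two halves $Z^\pm$ of the corridor are disjoint. Choose
$\delta<\dist(Z^-,Z^+)$ so small that every point outside the interior of $\Omega$ and within $\delta$
of $Z^\pm$ lies in $S^\pm$. Take $\ell$ from Lemma~\ref{lem:deep} for $Q_0$ and $\delta$, and at least
the level of $Q$. Restore all non-outer squares of level at most $\ell$, and then remove the squares
of $Z^\pm$.

Now (G1) and (G3) hold. For (G2), consider a maximal run of non-outer squares in a new chain joining
$Q_0^-$ to $Q_0^+$. If it uses no corridor square, it was present originally. Otherwise it stays
within $\delta$ of a single half $Z^\pm$. Both adjacent outer squares then meet $S^\pm$, and we
replace the run by $S^\pm$. We obtain a chain of the original configuration joining $Q_0^-$ to
$Q_0^+$, contrary to $I(Q_0)$. Nothing has changed outside $Q_0$, so (G2) holds. By finite
modification, almost surely,
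\begin{equation}\label{eq:pos}
\bbP(J(P)\mid\cF_P)>0\quad\Longrightarrow\quad\bbP(G_\infty(P)\mid\cF_P)>0.
\end{equation}

\emph{Step 2: good squares.} Fix the states of the ring squares. The other non-inner states affect the
events $G_L(P)$ only through finitely many data. The first datum is the set of covered cells of $5P$.
Form the clusters of these cells together with the removed ring squares. A chain from outside $5P$ can
reach an inner square only through a cluster that meets both $3P$ and $\partial(5P)$, and there are
finitely many of these by Lemma~\ref{lem:deep}. The remaining data record which of those clusters and
of the squares $Q_0^\pm$ are joined to one another by chains of non-inner squares, in $\cK(Q_0)$ and in
$\cW(Q_0)$, and whether such a chain joins $Q_0$ to $\partial(3Q_0)$.

Thus, after rescaling $P$ to unit size, the ring states leave only finitely many possibilities for the
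sequence $(G_L(P))_L$, viewed as events in the inner states. Call $P$ \emph{$L$-good} if, for each
possibility, either $G_\infty(P)$ has probability zero or $G_L(P)$ has probability at least $1/L$.
This condition depends only on the rescaled ring states, so it makes sense for every square $P$. Its
probability does not depend on $P$ and tends to one as $L\to\infty$. By \eqref{eq:pos}, summing over
the squares $P$ of level $k$ with $5P\subseteq Q_0$,
\begin{equation}\label{eq:good}
\sum_P\bbP\bigl(J(P),\ P\text{ is $L$-good}\bigr)\leq L\sum_P\bbP(G_L(P))
\leq9L\sum_{j=k}^{k+L}\varphi_j.
\end{equation}

\emph{Step 3: most levels are good.} Nested squares of different levels have disjoint families of ring
squares. Fix $L$ so that the probability $\eps$ of not being $L$-good satisfies $2M^2\sqrt\eps<1$. The
probability that some nested sequence $P_1\supset\dots\supset P_n$ in $Q_0$, with $P_k$ of level $k$,
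has fewer than $n/2$ good terms is at most $(2M^2\sqrt\eps)^n$. Almost surely this happens for only
finitely many $n$.

As noted in Step~1, no neighbourhood of a contact is covered by finitely many removed squares. So each
contact lies in a nested sequence of squares $P_k$, none of which lies in a removed square. For large
$k$ we have $5P_k\subseteq Q_0$, and different contacts give different squares. Hence the number of
good $P$ of level $k$ for which $J(P)$ holds has lower Ces\`aro limit at least $\tau/2$. Fatou's lemma
and \eqref{eq:good} finish the proof.
\end{proof}

\begin{lemma}\label{lem:two}
If Proposition~\ref{prop:sep} fails, then $\bbP(\tau\geq2)>0$.
\end{lemma}

\begin{proof}
Some window $R$ violates the proposition with positive probability. Only finitely many squares
straddle $\partial R$. By subdividing those that are removed, we may assume that the two clusters
consist of squares contained in $R$. Place scaled copies $R_1,R_2$ of $R$ in the interiors of the
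upper and lower halves of $Q_0$. With positive probability, each $R_i$ has an interior point $x_i$ in
the closures of two different clusters of squares contained in $R_i$.

Choose a window $\Delta_i$ in the interior of $R_i$, with $x_i$ in its interior, that contains neither
cluster. Subdivide the removed squares in $R_i$ that straddle $\partial\Delta_i$. Only finitely many
clusters of squares in $\Delta_i$ meet both $\partial\Delta_i$ and a fixed small neighbourhood of $x_i$.
So $x_i$ lies in the closures of two of them that are not joined within $R_i$. These contain squares
$S_i^-$ and $S_i^+$ with a side on $\partial\Delta_i$.

In $Q_0$ and outside $\Delta_1\cup\Delta_2$, draw four disjoint thin corridors from the middles of the
sides of $S_i^\pm$ to $Q_0^\pm$. Let $Z^\pm$ be the union of $Q_0^\pm$ and its two corridors. Choose
$\delta<\dist(Z^-,Z^+)$ so that the $\delta$-neighbourhood of $\Delta_i$ lies in $R_i$, and the points
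of $\Delta_i$ within $\delta$ of $Z^\pm$ lie in $S_i^\pm$. Take $\ell$ from Lemma~\ref{lem:deep} for
$3Q_0$ and $\delta$. Restore all squares of $\cW(Q_0)$ of level at most $\ell$ that lie in neither
$\Delta_i$, and then remove the corridor squares.

No chain in $\cW(Q_0)$ now joins $Q_0$ to $\partial(3Q_0)$. One joining $Q_0^-$ to $Q_0^+$ would have a
subchain without corridor squares joining $Z^-$ to $Z^+$. The runs of this subchain outside
$\Delta_1\cup\Delta_2$ have diameter less than $\delta$. So it would visit exactly one $\Delta_i$, stay
in $R_i$, and meet both $S_i^-$ and $S_i^+$. This is impossible. Hence $I(Q_0)$ holds and $x_1,x_2$ are
contacts. We changed only finitely many states.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Lemmas~\ref{lem:phi} and~\ref{lem:surgery} give $\bbE\tau<\infty$. Suppose that the proposition fails.
By Lemma~\ref{lem:two}, there is $j$ such that $Q_0$ has two contacts more than $M^{-j}$ apart with
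some probability $\theta>0$.

Let $n_k$ count the half-open squares of level $k$ that contain a contact of $Q_0$. If $Q$ has level
$k$, the event $G(Q)$ holds and $Q$ has two contacts more than $M^{-k-j}$ apart, then these are
contacts of $Q_0$ by Lemma~\ref{lem:concat}. The inequality in that lemma gives
$\bbE(n_{k+j}-n_k)\geq\theta\varphi_k$. Since $n_k\leq\tau$, summing over $k$ gives
$\theta\sum_k\varphi_k\leq j\,\bbE\tau<\infty$. Lemma~\ref{lem:surgery} now yields $\bbE\tau=0$, which
contradicts $\theta>0$.
\end{proof}

\section{Carpets and capacities}

\subsection{The components}
We return to $E$, regarding $Q_0$ as not removed and all other unit squares as removed. Near $Q_0$
this amounts to conditioning on an event of positive probability, so the almost sure statements
above remain valid. A \emph{hole} is a component of $\bbS^2\setminus E$, where
$\bbS^2=\bbR^2\cup\{\infty\}$. A point of the plane lies outside $E$ exactly when finitely many removed
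squares cover a neighbourhood of it. By \eqref{eq:V}, holes therefore correspond bijectively to
clusters. A hole is determined by its cluster, and the two have the same closure in the plane. By
Proposition~\ref{prop:sep}, different holes have disjoint closures.

We use three facts from plane topology. Two components of a compact subset of $\bbS^2$ are separated
by a Jordan curve in its complement. A simply connected, uniformly locally connected domain with more
than one boundary point is a Jordan domain. For both, see \cite[Chapter~VI]{Ne}. Finally, a
\emph{carpet} is a nowhere dense continuum in $\bbS^2$ whose complementary components, its
\emph{discs}, are Jordan domains with disjoint closures and diameters tending to zero. The boundaries
of the discs are its \emph{peripheral circles}. They are exactly the Jordan curves that do not
disconnect the carpet, so homeomorphisms between carpets preserve them \cite{Wh,BM}.

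\begin{proposition}\label{prop:carpet}
Almost surely, every nontrivial component $C$ of $E$ is a carpet of zero area whose peripheral circles
have square-summable diameters. Each disc $U$ of $C$ contains a unique hole $H(U)$ with
$\partial U\subseteq\partial H(U)$, and $\bbS^2\setminus U$ is a component of $\bbS^2\setminus H(U)$.
\end{proposition}

\begin{proof}
The area is zero because $p<1$. Suppose that a largest square $Q$ of a bounded hole has level $k$. Then
the ancestors of $Q$ are not removed, which has probability $p^{k-1}$. Independently of this, consider
the cluster of $Q$ among squares of level at least $k$. By Lemmas~\ref{lem:deep} and~\ref{lem:peierls}
and scaling, its expected squared diameter is $O(M^{-2k})$. Summing over $Q$ and $k$ shows that
$\sum_H(\diam H)^2<\infty$ over the bounded holes, almost surely.

Let $U$ be a component of $\bbS^2\setminus C$. It is simply connected. Exhaust it by increasing
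nontrivial continua $K_n$. Since $C$ is a component of $E\cup K_n$, a Jordan curve in $U\setminus E$
separates $K_n$ from $C$. The diameters of these curves are bounded below, so infinitely many of them
lie in one hole $H$. This hole has the two stated properties, and it is unique because holes have
disjoint closures. For the same reason, different components $U$ have disjoint closures. Their
boundaries have square-summable diameters because the holes do.

It remains to show that $U$ is uniformly locally connected. Fix $x\in\partial U$, and take a small
window $R$ that has $x$ in its interior and does not contain $H$. Each point of $H$ near $x$ lies in an
$R$-cluster that meets $\partial R$. Only finitely many such clusters come near $x$, and at most one
has $x$ in its closure. So all points of $H$ close enough to $x$ lie in a single $R$-cluster. By
\eqref{eq:V}, they are joined by paths in $H$ that stay arbitrarily close to $R$. Finally, if $y\in U$
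is close to $x$, the segment from $y$ towards $x$ meets one of the separating curves in $H$ before it
leaves $U$. Compactness of $\partial U$ completes the proof.
\end{proof}

\subsection{An exact invariant}
Let $C\subseteq\bbR^2$ be any carpet of zero area whose peripheral circles have square-summable
diameters. Let $\cD(C)$ consist of the continuous functions $u\colon C\to\bbR$ such that, for each
$\lambda\geq1$,
\[
\lim_{\delta\to0}\ \sup\sum_i|u(x_i)-u(y_i)|^2=0.
\]
The supremum is over finite families of pairs in $C$ with $|x_i-y_i|\leq\delta$ and
$|x_i-y_i|\leq\lambda|x_i-x_j|$ for all $j\neq i$. The class $\cD(C)$ is a vector space closed under
maxima and minima. It contains the Lipschitz functions, because the open balls of radius
$|x_i-y_i|/(2\lambda)$ about the $x_i$ are disjoint and lie in the $\delta$-neighbourhood of $C$.

Let $\Gamma_0\neq\Gamma_1$ be peripheral circles. Call $u\in\cD(C)$ \emph{admissible} if $0\leq u\leq1$,
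$u=0$ on $\Gamma_0$ and $u=1$ on $\Gamma_1$. Writing $\osc_\Gamma u=\max_\Gamma u-\min_\Gamma u$ and
summing over all peripheral circles, put
\[
\cE(u)=\sum_\Gamma(\osc_\Gamma u)^2,\qquad
\capa(C;\Gamma_0,\Gamma_1)=\inf\{\cE(u)\colon u\text{ admissible}\}.
\]
The capacity is finite, since Lipschitz functions have finite energy.

\begin{lemma}[Invariance]\label{lem:inv}
If $f\colon C\to C'$ is a quasisymmetric homeomorphism between two such carpets, then
$\capa(C;\Gamma_0,\Gamma_1)=\capa(C';f(\Gamma_0),f(\Gamma_1))$.
\end{lemma}

\begin{proof}
The map $f$ is uniformly continuous, and it sends a family of pairs with constant $\lambda$ to one with
constant $\eta(\lambda)$. The same applies to $f^{-1}$. So composition with $f$ is a bijection from
$\cD(C')$ to $\cD(C)$. It preserves $\cE$ because $f$ preserves peripheral circles.
\end{proof}

\begin{lemma}[Segments]\label{lem:line}
Let $u\in\cD(C)$. For almost every horizontal or vertical line, the following holds. If a segment
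$\sigma$ of the line has its endpoints in discs $U,U'$, then for $z\in\partial U$ and
$z'\in\partial U'$,
\[
|u(z)-u(z')|\leq\sum_{\text{discs }V\text{ meeting }\sigma}\osc_{\partial V}u.
\]
\end{lemma}

\begin{proof}
Consider the squares $Q$ of a grid of mesh $\delta$ that meet $C$. Dividing them into four parity
classes and taking $\lambda=1$ shows that $\sum_Q(\osc_{C\cap Q}u)^2\to0$ as $\delta\to0$. The integral,
over horizontal lines $L$, of the measure of $u(C\cap L)$ is at most $\sum_Q\delta\osc_{C\cap Q}u$. This
tends to zero by Cauchy--Schwarz. So $u(C\cap L)$ is null for almost every $L$, and likewise for
vertical lines.

We may assume that $U\neq U'$. Give the endpoints of $\sigma$ the values $u(z)$ and $u(z')$, and extend
$u$ linearly across the gaps of $C\cap\sigma$. The image of the resulting continuous function is an
interval. It is covered by a null set and the intervals $u(\partial V)$, where $V$ meets $\sigma$.
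\end{proof}

\begin{lemma}[Strong maximum principle]\label{lem:smp}
For every peripheral circle $\Gamma_*\neq\Gamma_0$,
\[
\inf\{\cE(u)\colon u\text{ admissible},\ u=0\text{ on }\Gamma_*\}>\capa(C;\Gamma_0,\Gamma_1).
\]
\end{lemma}

\begin{proof}
Otherwise there are admissible $u_n$, vanishing on $\Gamma_*$, whose energies tend to the capacity
$\kappa$. Pass to a subsequence along which $a(\Gamma)=\lim\min_\Gamma u_n$ and
$b(\Gamma)=\lim\max_\Gamma u_n$ exist for every $\Gamma$. Choose $t_n\to0$ so slowly that
$\cE(u_n)-\kappa\leq t_n^2$, and that each of the countably many sequences $\min_\Gamma u_n$ and
$\max_\Gamma u_n$ with limit zero is $o(t_n)$. Put $g_n=\min\{u_n/t_n,1\}$.

Fix $\theta>0$, and call $\Gamma$ \emph{far} if $\dist(\Gamma,\Gamma_0)\geq\theta$. Put
$w=\min\{1,\dist(\cdot,\Gamma_0)/\theta\}$. For large $n$, the function $v=\max\{u_n,t_nw\}$ is
admissible. On every circle, $(\osc v)^2\leq(\osc u_n)^2+t_n^2(\osc w)^2$. On a far circle,
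$\osc v=\osc u_n-t_n\osc g_n$, so $(\osc v)^2\leq(\osc u_n)^2-t_n\osc u_n\osc g_n$. Since
$\cE(v)\geq\kappa$, it follows that
\begin{equation}\label{eq:smp}
\sum_{\Gamma\text{ far}}\osc_\Gamma u_n\,\osc_\Gamma g_n\leq t_n\bigl(1+\cE(w)\bigr).
\end{equation}
As $\osc u_n\geq t_n\osc g_n$, the sequences $(\osc_\Gamma g_n)_{\Gamma\text{ far}}$ are bounded in
$\ell^2$.

On a fixed far circle, $g_n$ converges uniformly to the constant
$\chi(\Gamma)=\mathbf1_{\{a(\Gamma)>0\}}$. This is clear if $a(\Gamma)>0$ or $b(\Gamma)=0$. If
$a(\Gamma)=0<b(\Gamma)$, then $\min_\Gamma g_n\to0$, and $\osc_\Gamma g_n\to0$ by \eqref{eq:smp}. Hence
$(\osc_\Gamma g_n)_{\Gamma\text{ far}}$ tends to zero weakly in $\ell^2$.

Let $U_0$ be the disc bounded by $\Gamma_0$. Take a horizontal or vertical segment that avoids
$\overline{U_0}$ and has its endpoints in discs $U,U'$. For small $h$, its perpendicular translates by
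at most $h$ have the same properties. For small $\theta$, all discs meeting these translates have far
boundaries. Integrating Lemma~\ref{lem:line} over the translates gives
\[
2h\,|\chi(\partial U)-\chi(\partial U')|
\leq\lim_{n\to\infty}\sum_{\partial V\text{ far}}\min\{2h,\diam V\}\osc_{\partial V}g_n=0.
\]
Any two discs other than $U_0$ are joined by an axis-parallel polygonal path avoiding
$\overline{U_0}$. After a small translation, its corners avoid $C$. So $\chi$ is constant on the circles
other than $\Gamma_0$. This contradicts $\chi(\Gamma_1)=1$ and $\chi(\Gamma_*)=0$.
\end{proof}

\section{Proof of rigidity and of the classification}

A pair of removed squares $(a,b)$ \emph{marks} $(C,U_0,U_1)$ if $U_0\neq U_1$ are discs of a nontrivial
component $C$, and the interiors of $a,b$ lie in $H(U_0),H(U_1)$, respectively. A pair marks at most
one triple, because
\begin{equation}\label{eq:mark}
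\bbS^2\setminus U_1\text{ is the component of }\bbS^2\setminus H(U_1)
\text{ containing the interior of }a.
\end{equation}
Every such triple is marked by some pair. When $(a,b)$ marks $(C,U_0,U_1)$, we put
$\capa(a,b)=\capa(C;\partial U_0,\partial U_1)$.

\begin{proposition}[No coincidences]\label{prop:atoms}
Fix squares $a,b,a',b'$ and a number $c$. Each of the following events has probability zero.
\begin{enumerate}[(i)]
\item The pair $(a,b)$ marks a triple and $\capa(a,b)=c$.
\item Both pairs mark triples, $\capa(a,b)=\capa(a',b')$, and the hole of $a$ is not $H(U)$ for any
disc $U$ of the carpet marked by $(a',b')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be either event. We work with the law that is not conditioned on survival.

\emph{The perturbation.} Take $n$ large and put $s=nM^{-n}$. Let $\cQ$ be the set of squares of level
$n$ in $Q_0$ whose parent is retained, so that $\bbE\#\cQ=p^{n-1}M^{2n}$. We couple configurations
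$\omega,\omega'$ that agree outside $\cQ$, using independent uniform variables $\xi_Q\in[0,1]$. In
$\omega$, a square $Q\in\cQ$ is removed if $\xi_Q<1-p$.

To build $\omega'$, begin with no square of $\cQ$ removed. As long as some unexamined $Q\in\cQ$ meets
the current cluster of $a$, examine the first such square and remove it if $\xi_Q<1-p+s$. At the end,
give all unexamined squares their states in $\omega$. These last squares do not join the cluster of
$a$. Every square removed in $\omega$ is removed in $\omega'$, and all additional removed squares belong
to the cluster of $a$. Thus every hole of $\omega'$, other than that of $a$, is a hole of $\omega$.

By the chain rule, the relative entropy of the law of $\omega'$ with respect to that of $\omega$ is at
most
\[
\frac{s^2\,\bbE\#\cQ}{p(1-p)}=\frac{n^2p^{n-2}}{1-p}\longrightarrow0.
\]
So their total variation distance tends to zero. The event $A$ can be approximated in probability by
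events depending on finitely many squares, and on these squares $\omega$ and $\omega'$ agree for large
$n$. Therefore
\begin{equation}\label{eq:stable}
\bbP(\omega\in A,\ \omega'\notin A)\longrightarrow0.
\end{equation}

\emph{The hole grows.} Let $\omega\in A$, and let $(a,b)$ mark $(C,U_0,U_1)$. By \eqref{eq:V}, no arc
of $\partial U_0$ lies in the grid of level $n$. The squares of level $n$ whose interiors meet
$\partial U_0$ therefore cover $\partial U_0$, and there are at least $M^n\diam\partial U_0$ of them.
Each belongs to $\cQ$ and is not removed in $\omega$. Each meets the cluster of $a$ in $\omega$, so it is
examined. Given $\omega$, they are thus removed in $\omega'$ independently with probability $s/p$. Since
$sM^n\to\infty$, the probability that $\omega\in A$ and none of them is removed in $\omega'$ tends to
zero.

By \eqref{eq:stable}, it now suffices to show that $\omega,\omega'\in A$ is impossible when one such
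square $Q$ is removed in $\omega'$.

\emph{The capacity increases.} Let $(a,b)$ mark $(C',U_0',U_1')$ in $\omega'$. The hole of $b$ is
unchanged, so $U_1'=U_1$ by \eqref{eq:mark}, and hence $C'\subseteq C$. For any disc $U'\neq U_0'$ of
$C'$, the hole $H(U')$ is a hole of $\omega$, so it lies in a disc $U$ of $C$. Then
$\partial U'\subseteq C\cap\overline U=\partial U$. Both are Jordan curves, so $U'=U$. It follows that
$C\setminus C'$ and all the remaining discs of $C$, including $U_0$, lie in $U_0'$.

The interior of $Q$ lies in $U_0'$. It also meets the exterior of the Jordan domain $U_0$, so it meets a
disc $U_*\neq U_0$ of $C$. Hence $U_*\subseteq U_0'$.

Let $u'$ be admissible for $(C';\partial U_0',\partial U_1)$, and let $0<\eps<1$. Extend
$\max\{u'-\eps,0\}/(1-\eps)$ by zero to $C$. The extension $u$ vanishes in a neighbourhood of
$C\cap\overline{U_0'}$, so it belongs to $\cD(C)$. It is admissible for
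$(C;\partial U_0,\partial U_1)$, vanishes on $\partial U_*$, and satisfies
$\cE(u)\leq(1-\eps)^{-2}\cE(u')$. By Lemma~\ref{lem:smp}, $\capa(a,b)$ is strictly larger in $\omega'$
than in $\omega$. This settles (i).

In case (ii), apply the same comparison to the carpets marked by $(a',b')$. For the carpet in
$\omega'$, every hole $H(U')$ is a hole of $\omega$. So this carpet is contained in the one for $\omega$,
and all its discs are discs of that carpet. The two marked triples are therefore equal. Thus
$\capa(a',b')$ is unchanged while $\capa(a,b)$ increases, which settles (ii).
\end{proof}

Almost surely, every alive square contains a nontrivial component of $E$. Indeed, the number of its
retained descendants tends to infinity. Each of them independently has a fixed positive probability
of containing a nontrivial component in its interior.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
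(i) By Lemma~\ref{lem:inv}, all nontrivial components that are equivalent to $S$, in any realisation
satisfying Proposition~\ref{prop:carpet}, have the same countable set of capacities. Apply
Proposition~\ref{prop:atoms}(i) to each value in this set and each pair of squares.

(ii) Suppose that $C\neq\widetilde C$ are equivalent components. Choose discs $U_0\neq U_1$ of $C$ such
that $U_0$ does not contain $\widetilde C$. The closure of $H(U_0)$ is then disjoint from
$\widetilde C$. By Lemma~\ref{lem:inv}, one of the countably many null events in
Proposition~\ref{prop:atoms}(ii) occurs.

(iii) Let $f\colon V\to V'$ be such a homeomorphism, and let $x\in V$. There are nontrivial components
$C_n\subseteq V$ that converge to $x$. Each lies in a subset of $V$ that is compact and open in $E$. The
image of that subset is again compact and open in $E$, so $f(C_n)$ is a component of $E$. By (ii),
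$f(C_n)=C_n$. Hence $f(x)=x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is part of Theorem~\ref{thm:dust}. Otherwise we may assume that
$p'\geq p_c(2,M')$. Condition on $E'$ and choose a nontrivial component $S$ of it. An equivalence would
map $S$ onto a nontrivial component of $E$. If $p<p_c(2,M)$, almost surely there is no such component.
If $p\geq p_c(2,M)$, almost surely none is equivalent to $S$, by Theorem~\ref{thm:rigid}(i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and
ferromagnetic models. \emph{J. Stat. Phys.}, \textbf{63} (1991), 817--835.

\bibitem{AEP} R.~Anttila, S.~Eriksson-Bique, and A.~Py\"or\"al\"a. Quasisymmetric mappings on two
variants of fractal percolation. Preprint (2025), \texttt{arXiv:2510.06900}.

\bibitem{AT} J.~S.~Athreya and S.~Troscheit. The quasi-isometry classes of Galton--Watson trees.
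Preprint (2026), \texttt{arXiv:2609.23882}.

\bibitem{BS} R.~Basu and A.~Sly. Lipschitz embeddings of random sequences. \emph{Probab. Theory
Related Fields}, \textbf{159} (2014), 721--775.

\bibitem{BM} M.~Bonk and S.~Merenkov. Quasisymmetric rigidity of square Sierpi\'nski carpets.
\emph{Ann. of Math. (2)}, \textbf{177} (2013), 591--643.

\bibitem{Ch} S.~Chatterjee. A general method for lower bounds on fluctuations of random variables.
\emph{Ann. Probab.}, \textbf{47} (2019), 2140--2171.

\bibitem{CCD} J.~T.~Chayes, L.~Chayes, and R.~Durrett. Connectivity properties of Mandelbrot's
percolation process. \emph{Probab. Theory Related Fields}, \textbf{77} (1988), 307--324.

\bibitem{DS} G.~David and S.~Semmes. \emph{Fractured fractals and broken dreams}. Oxford University
Press, 1997.

\bibitem{DM} F.~M.~Dekking and R.~W.~J.~Meester. On the structure of Mandelbrot's percolation process
and other random Cantor sets. \emph{J. Stat. Phys.}, \textbf{58} (1990), 1109--1126.

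\bibitem{FF} K.~Falconer and T.~Feng. Fractal percolation on statistically self-affine carpets.
\texttt{arXiv:2401.02829}.

\bibitem{He} J.~Heinonen. \emph{Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem{KT} I.~Kolossv\'ary and S.~Troscheit. Recent progress on fractal percolation.
\texttt{arXiv:2508.08150}.

\bibitem{LZ} H.~Liu and Z.~Zhuang. Schramm--Loewner evolution contains a topological Sierpi\'nski
carpet when $\kappa$ is close to $8$. Preprint (2025), \texttt{arXiv:2506.09609}.

\bibitem{LL} J.~J.~Luo and K.-S.~Lau. Lipschitz equivalence of self-similar sets and hyperbolic
boundaries. \emph{Adv. Math.}, \textbf{235} (2013), 555--579.

\bibitem{Ma} J.~Mal\'y. Absolutely continuous functions of several variables. \emph{J. Math. Anal.
Appl.}, \textbf{231} (1999), 492--508.

\bibitem{MT} J.~Miller and Y.~Tian. Quasisymmetric rigidity of the Brownian sphere. Preprint (2026),
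\texttt{arXiv:2606.10973}.

\bibitem{Ne} M.~H.~A.~Newman. \emph{Elements of the topology of plane sets of points}. Second
edition, Cambridge University Press, 1951.

\bibitem{Nt} D.~Ntalampekos. \emph{Potential theory on Sierpi\'nski carpets}. Lecture Notes in
Mathematics \textbf{2268}, Springer, 2020.

\bibitem{RS} E.~Rossi and V.~Suomala. Fractal percolation and quasisymmetric mappings. \emph{Int.
Math. Res. Not. IMRN}, \textbf{2021}, no.~10, 7372--7393.

\bibitem{Sch} O.~Schramm. Transboundary extremal length. \emph{J. Anal. Math.}, \textbf{66} (1995),
307--329.

\bibitem{Wh} G.~T.~Whyburn. Topological characterization of the Sierpi\'nski curve. \emph{Fund.
Math.}, \textbf{45} (1958), 320--324.
\end{thebibliography}
\end{document}
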